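# Global regularity for large three-dimensional potential flows beneath an elastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free-boundary system of Kukavica and Tuffaha, in which a three-dimensional incompressible Euler flow is bounded above by an elastic plate, with no viscosity and no damping. For horizontally periodic potential flows in infinite depth, we prove that smooth data of arbitrary size give global smooth solutions. In finite depth, the only possible singularity is contact of the plate with the bottom.

## 1. Introduction

Let $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$, $b\in(0,\infty]$ and $g\ge0$. The fluid occupies
$$\Omega(t)=\{(x,y)\in\mathbb T^2\times\mathbb R:\ -b<y<h(t,x)\},\qquad \int h\,dx=0,$$
and the plate is $\Sigma(t)=\{y=h\}$. We write $\nabla,\Delta$ for the horizontal operators, $D=\nabla_{x,y}$, and $\mathbf n=(-\nabla h,1)$. The Euler–plate system is
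$$
\begin{cases}
\mathbf u_t+\mathbf u\cdot D\mathbf u+DP=-ge_3,\quad \operatorname{div}\mathbf u=0&\text{in }\Omega(t),\\
h_t=\mathbf u\cdot\mathbf n,\quad h_{tt}+\Delta^2h=P&\text{on }\Sigma(t),\\
\mathbf u\cdot e_3=0&\text{on }y=-b\ \text{ if } b<\infty .
\end{cases}\tag{1.1}
$$
The period and the material constants are normalized; their values play no role. We consider potential flows: $\mathbf u=D\phi\in L^2(\Omega)$ with $\phi$ periodic in $x$. Such a flow is determined by $(h,h_t)$. The energy
$$E=\tfrac12\Big(\|h_t\|_{L^2}^2+\|\Delta h\|_{L^2}^2+g\|h\|_{L^2}^2+\int_\Omega|D\phi|^2\Big)$$
is conserved.

### Previous results

In three dimensions the known theory is local in time. Kukavica and Tuffaha [KT] proved local existence and uniqueness, allowing vorticity. Aydın, Kukavica and Tuffaha [AyKT] lowered the required regularity to $\mathbf u\in H^{5/2+}$. Ingimarson, Kukavica and Tuffaha [IKT] proved a blow-up criterion for the fluid, assuming that the boundary motion stays regular.

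The global results concern two-dimensional potential flows of infinite depth.

* Alazard, Kukavica and Tuffaha [AKT] constructed periodic global weak solutions. They note that in three dimensions their proof would need $\Delta^{2+\varepsilon}$ in place of $\Delta^2$.
* Alazard, Shao and Yang [ASY] proved global well-posedness and propagation of regularity on the line.
* Wang and Yang [WY] treated a damped beam on the line, for a larger class of data.

These proofs use that the energy bounds the slope of the interface. That fails in three dimensions, because $H^2(\mathbb T^2)\not\subset W^{1,\infty}$. We know of no earlier global existence theorem for the Cauchy problem (1.1) in three dimensions, for either weak or strong solutions.

### New results

**Theorem 1.** *Let $h_0,h_1\in C^\infty(\mathbb T^2)$ have mean zero, with $\min h_0>-b$. There is a unique maximal smooth potential solution of (1.1) on an interval $[0,T^*)$ with $(h,h_t)(0)=(h_0,h_1)$.*

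1. *If $b=\infty$, then $T^*=\infty$.*
2. *If $b<\infty$ and $T^*<\infty$, then $\min_x h(t,x)\to-b$ as $t\to T^*$. In particular $T^*=\infty$ if $E<c_0b^2$, where $c_0>0$ is an absolute constant.*
3. *As long as $h+b\ge 2d>0$ (always, if $b=\infty$),*
$$\|h(t)\|_{H^4}+\|h_t(t)\|_{H^2}\le\exp(Ce^{Ct}),\tag{1.2}$$
*where $C$ depends only on $b,g,d$ and a bound for $\|h_0\|_{H^4}+\|h_1\|_{H^2}$.*

For rough data we use the surface formulation of [AKT, ASY]. Put $v=h_t$ and $(V,B)=D\phi|_\Sigma$, and let $\psi=\phi|_\Sigma$, normalized to have mean zero. Let $G=G(h)$ be the Dirichlet-to-Neumann operator, so that $v=G\psi$. Put
$$m=v+\psi,\qquad S=S(h)=(1+G)^{-1},\qquad N=\tfrac12(|V|^2+B^2)-vB .$$
Then $\psi=Sm$. Bernoulli's law gives $P|_\Sigma=-\psi_t-N-gh$ up to a function of time. Hence (1.1) is equivalent to
$$h_t=m-Sm,\qquad m_t+\Delta^2h+gh+N=0.\tag{1.3}$$
In (1.3) and the equations derived from it, the mean of $N$ is understood to be removed. Let $\mathcal H^s$ be the space of mean-zero pairs $(h,m)\in H^{s+2}\times H^s$.

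**Theorem 2.** *Let $b=\infty$.*

1. *For each integer $s\ge2$, every datum in $\mathcal H^s$ gives a unique solution of (1.3) in $C([0,\infty);\mathcal H^s)$, depending continuously on the datum.*
2. *Every datum in the energy space $\mathcal H^0$ gives a global distributional solution in $L^\infty_t\mathcal H^0$, with $h\in L^q_{\rm loc}([0,\infty);W^{1,\infty})$ for all $q<\infty$. Here, as in [AKT], $N$ is interpreted as $\operatorname{div}\int_{-\infty}^h\phi_y\nabla\phi\,dy$.*

We do not treat flows with vorticity, and we do not decide whether contact can occur.

### Method

As in [ASY], we view (1.3) as a Schrödinger equation, but here its forcing loses a full derivative. The proof has three steps.

1. Rellich's identity gives elliptic estimates whose constants are *polynomial* in the slope. Combined with the short-time Strichartz estimates of Burq, Gérard and Tzvetkov [BGT], this shows that every power of the slope is locally integrable in time.
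2. We build a modified energy from one time derivative of the solution, in the spirit of [PTV]. Its derivative is one explicit trilinear form, with a coefficient depending on $\nabla h$, plus controlled errors.
3. We bound this form with the loss of a single logarithm. Its resonant frequencies are nearly orthogonal, and we use a periodic version of the angularly refined bilinear estimate of [CKSTT, Lemma 8.2].

One logarithm is the loss that a double-exponential bound allows.

## 2. Notation and shape derivatives

We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb T^2)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. Functions on $\Sigma$ are regarded as functions of $x$. The letters $\lambda,\mu,\nu,\Lambda$ denote dyadic numbers $\ge1$. A function has *frequency $\lambda$* if its spectrum lies in $\lambda/2\le|\xi|\le2\lambda$. We write $f=\sum_\lambda f_\lambda$ for the smooth Littlewood–Paley decomposition of a mean-zero function.

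For mean-zero $f$, let $\Phi f$ be the harmonic function with Neumann data $f$:
$$\int_\Omega D\Phi f\cdot D\varphi=\langle f,\varphi|_\Sigma\rangle\qquad\text{whenever } D\varphi\in L^2(\Omega).$$
Let $Rf$ be its mean-zero trace. Thus $R=G^{-1}\ge0$, $\phi=\Phi v$ and $\psi=Rv$. We write $R(f,f')=\langle Rf,f'\rangle$. Derivatives with respect to $h$ are denoted by $R'[\zeta]$, $R''[\zeta_1,\zeta_2]$, and so on, and $R^{(k)}_\zeta=\partial_s^kR(h+s\zeta)|_{s=0}$.

**Lemma 2.1.** *Let $h,\zeta,f,f'$ be smooth, $\chi=\Phi f$, $\chi'=\Phi f'$, and*
$$\mathbf T=(D\chi\cdot D\chi')e_3-\chi_yD\chi'-\chi'_yD\chi .$$
*Let $X$ be a smooth function on $\overline\Omega$ that equals $\zeta$ on $\Sigma$ and vanishes near the bottom (at large depth if $b=\infty$). Then*
$$R'[\zeta](f,f')=-\int_\Omega DX\cdot\mathbf T=-\int_{\mathbb T^2}\zeta\,\mathbf T\cdot\mathbf n\,dx,\tag{2.1}$$
*and for $k=2,3$, with an absolute constant,*
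$$|R^{(k)}_\zeta(f,f')|\le C\|DX\|_{L^\infty}^{k-2}\,\big\||DX|D\chi\big\|_{L^2(\Omega)}\big\||DX|D\chi'\big\|_{L^2(\Omega)}.\tag{2.2}$$

*Proof.* Pull the domain of $h+s\zeta$ back to $\Omega$ by $(x,y)\mapsto(x,y+sX)$. The Dirichlet integral becomes $\int A_sD\varphi\cdot D\varphi$, where $A_s$ is a fixed smooth function of $sDX$ and
$$A_s=I+s(X_yI-e_3\otimes DX-DX\otimes e_3)+O(s^2).$$
Let $\Pi$ be the orthogonal projection of $L^2(\Omega)^3$ onto gradients. Then
$$R(h+s\zeta)(f,f')=\big((\Pi A_s\Pi)^{-1}D\chi,D\chi'\big)_{L^2(\Omega)}.$$
One derivative gives the first equality in (2.1), and $\operatorname{div}\mathbf T=0$ gives the second. The $k$-th derivative of the inverse at $s=0$ is a linear combination of products $\Pi A^{(k_1)}\Pi\cdots\Pi A^{(k_r)}\Pi$ with $k_i\ge1$ and $\sum k_i=k$. Since $|A^{(j)}|\le C|DX|^j$, we get (2.2). ∎

In particular,
$$\langle\zeta,N\rangle=-\tfrac12R'[\zeta](v,v),\tag{2.3}$$
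which together with (1.3) gives conservation of $E$. Formula (2.1) is equivalent to Lannes's formula [L], $G'[\zeta]\psi=-G(B\zeta)-\operatorname{div}(V\zeta)$. Hence
$$S'[\zeta]m=(1-S)(B\zeta)+S\operatorname{div}(V\zeta).\tag{2.4}$$

**Conventions for §§3–6.** We fix a smooth solution on a time interval where $h+b\ge2d$, with $0<d\le1$. Implicit constants depend only on $b,g,d$ and a bound for $E$. Thus $\|h\|_{H^2}+\|v\|_2\lesssim1$. Put
$$w=h_{tt},\qquad L(t)=2+\|\nabla h(t)\|_\infty,\qquad \mathcal Q(t)=\|\Delta^2h\|_2^2+\|\Delta v\|_2^2 .$$
The exponent in $L^C$ is independent of the solution and may increase from line to line.

If $\mathcal Q\le\Lambda^4$ with $\Lambda\ge2$, put $c_\lambda=\min(1,\Lambda^2/\lambda^2)$. Then $\|\nabla^2h_\lambda\|_2+\|v_\lambda\|_2\lesssim c_\lambda$. Interpolation and Bernstein's inequality give
$$\|h\|_{H^{k+2}}+\|v\|_{H^k}\lesssim\Lambda^k\quad(0\le k\le2),\qquad \|\nabla^2h\|_\infty+\|v\|_\infty\lesssim\Lambda,\qquad L\lesssim\log\Lambda .\tag{2.5}$$

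## 3. Elliptic estimates with polynomial constants

Near the plate we use the coordinate $z=y-h(x)$, the layers $\Omega_\varepsilon=\{-\varepsilon<z<0\}$, and the gradient $\bar D=\nabla_{x,z}$. In these coordinates the Laplacian is $\operatorname{div}(A\bar D)$ and $\mathbf n\cdot D=e_3\cdot A\bar D$, where
$$A=\begin{pmatrix}I&-\nabla h\\-\nabla h^{T}&1+|\nabla h|^2\end{pmatrix},\qquad L^{-2}\lesssim A\lesssim L^2 .$$
Fix a smooth cutoff $\vartheta(z)$ equal to $1$ near $0$ and to $0$ for $z\le-d$.

The trace inequality in $\Omega_d$ gives
$$\|D\Phi f\|_{L^2(\Omega)}\lesssim L\|f\|_{H^{-1/2}}.\tag{3.1}$$
Integrating Rellich's identity $\operatorname{div}(|D\varphi|^2e_3-2\varphi_yD\varphi)=-2\varphi_y\Delta_{x,y}\varphi$ against $\vartheta$ gives
$$\|D\varphi|_\Sigma\|_2^2\lesssim\|\mathbf n\cdot D\varphi|_\Sigma\|_2^2+L\|D\varphi\|^2_{L^2(\Omega_d)}+\|\Delta_{x,y}\varphi\|^2_{L^2(\Omega_d)},\tag{3.2}$$
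with a constant independent of the period. Therefore, using duality for the second bound,
$$\|D\Phi f|_\Sigma\|_2+\|Rf\|_{H^1}\lesssim L^C\|f\|_2,\qquad \|Rf\|_2\lesssim L^C\|f\|_{H^{-1}}.\tag{3.3}$$
In particular,
$$\|(V,B)\|_2+\|\psi\|_{H^1}+\|N\|_1\lesssim L^C.\tag{3.4}$$

**Lemma 3.1.** *At any time when $\mathcal Q\le\Lambda^4$,*
$$\|D\phi\|_{L^2(\Omega_{2d/\Lambda})}\lesssim L^C\Lambda^{-1/2},\qquad\|D\phi\|_{L^\infty(\Omega_{d/\Lambda})}\lesssim L^C\Lambda,\tag{3.5}$$
$$\|\psi\|_{H^3}+\|N\|_{H^1}\lesssim L^C\Lambda^2,\qquad\|\nabla\psi\|_\infty+\|N\|_2\lesssim L^C\Lambda,\tag{3.6}$$
$$\|w+\Delta^2h\|_2\lesssim L^C\Lambda,\qquad\|w\|_{H^{-1/2}}\lesssim L^C\Lambda^{3/2}.\tag{3.7}$$

*Proof.* Since $\mathbf u=D\phi$ is harmonic, $|D\mathbf u|^2=\operatorname{div}(\mathbf u\cdot D\mathbf u)$. The flux of $\mathbf u\cdot D\mathbf u$ through the bottom vanishes, and on $\Sigma$,
$$\mathbf n\cdot(\mathbf u\cdot D\mathbf u)=V\cdot\nabla v+\nabla^2h(V,V)-v\operatorname{div}V .$$
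Hence, by (2.5) and (3.4),
$$\|D\mathbf u\|^2_{L^2(\Omega)}=\int_{\mathbb T^2}\big(2V\cdot\nabla v+\nabla^2h(V,V)\big)\lesssim L^C\Lambda .$$
Integrating along vertical segments gives $\|\mathbf u\|^2_{L^2(\Omega_\varepsilon)}\le2\varepsilon\|\mathbf u|_\Sigma\|_2^2+2\varepsilon^2\|D\mathbf u\|_{L^2(\Omega)}^2$. This proves the first bound in (3.5).

Now dilate: replace $h,\phi,v$ by $\Lambda h(\cdot/\Lambda)$, $\phi(\cdot/\Lambda)$, $\Lambda^{-1}v(\cdot/\Lambda)$. The slope is unchanged, and on the dilated torus
$$\|\nabla A\|_{H^2}+\|v\|_{H^2}+\|\bar D\phi\|_{L^2(\Omega_{2d})}\lesssim L^C .$$
Sobolev constants are uniform in the period, so $\nabla A$ is also bounded by $L^C$ in $L^\infty\cap W^{1,4}$. For $\varphi=\partial_x^\alpha\phi$, with derivatives taken at fixed $z$,
$$\operatorname{div}(A\bar D\varphi)=-\operatorname{div}([\partial^\alpha,A]\bar D\phi),\qquad e_3\cdot A\bar D\varphi|_{z=0}=\partial^\alpha v-e_3\cdot[\partial^\alpha,A]\bar D\phi .\tag{3.8}$$
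Test this with $\varphi$ times the square of a cutoff in $z$, first for $|\alpha|=1$ and then for $|\alpha|=2$. After each step recover the vertical derivatives from the equation, using $A_{33}\ge1$. At the second step the commutator is bounded in $L^2$ by
$$\|\nabla A\|_{L^\infty}\|\bar D^2\phi\|_{L^2}+\|\nabla^2A\|_{L^4}\|\bar D\phi\|_{L^4},$$
which the first step controls. Each step costs only a power of $L$, so $\|\bar D\phi\|_{H^2(\Omega_d)}\lesssim L^C$. In particular $\|\bar D\phi\|_{L^\infty(\Omega_d)}\lesssim L^C$.

For $|\alpha|=2$, the two right sides in (3.8) are now bounded by $L^C$ in $L^2(\Omega_d)$ and $L^2(\{z=0\})$ respectively. Apply (3.2) to $\varphi$, note that $\bar D\phi|_{z=0}=(\nabla\psi,B)$, and undo the dilation. We obtain the second bound in (3.5), and
$$\|(\nabla\psi,B)\|_{H^2}\lesssim L^C\Lambda^2 .$$
By interpolation with (3.4), the functions $\nabla\psi$, $B$ and $V=\nabla\psi-B\nabla h$ are $O(L^C\Lambda)$ in $H^1\cap L^\infty$. This proves (3.6).

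Finally, (1.3) reads $w+Rw+R'[v]v+\Delta^2h+gh+N=0$, that is,
$$(1+R)(w+\Delta^2h)=R\Delta^2h-R'[v]v-gh-N .$$
By (2.1) and (3.3), $\|R'[v]v\|_2\lesssim L^C\|v\|_\infty$ and $\|R\Delta^2h\|_2\lesssim L^C\|h\|_{H^3}$. Since $R\ge0$, the first bound in (3.7) follows. The second then follows from (2.5). ∎

## 4. Dispersion and integrability of the slope

The function $U=m+i\Delta h$ solves
$$U_t-i\Delta U=\mathcal F:=-N-gh-i\Delta\psi .$$
By (3.4), (3.6) and Bernstein's inequality,
$$\|U_\lambda\|_2+\lambda^{-1}\|\mathcal F_\lambda\|_2\lesssim\begin{cases}L^C&\text{always},\\ L^Cc_\lambda&\text{if }\mathcal Q\le\Lambda^4.\end{cases}\tag{4.1}$$

A *free wave* is a function $e^{\pm it\Delta}f$ with $\|f\|_2\le1$. Fix a real Schwartz function $\rho$ with $\rho\ge1$ on $[-2,2]$ and $\operatorname{supp}\hat\rho\subset[-1,1]$.

**Lemma 4.1.** *Let $u$ be a free wave of frequency $\nu\le\lambda$, and let $u'$ be one of frequency $\lambda'\in[\lambda/4,\lambda]$.*

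*(a) If $|I|\lesssim1/\nu$, then $\|u\|_{L^4(I\times\mathbb T^2)}\lesssim1$ and $\|u\|^2_{L^2(I;L^\infty)}\lesssim\log2\nu$.*

*(b) $\|\rho(\lambda t)uu'\|_{L^2(\mathbb R\times\mathbb T^2)}\lesssim(\nu/\lambda)^{1/2}$.*

*(c) Suppose that $u,u'$ have the same sign and $1\le K\le c\nu$, with $c$ a small absolute constant. Let $[uu']_K$ be the part of the product coming from pairs of frequencies with $|\xi\cdot\eta|\le K\lambda$. Then*
$$\|\rho(\lambda t)[uu']_K\|_{L^2(\mathbb R\times\mathbb T^2)}\lesssim(K/\nu)^{1/2}.$$

*Proof.* (a) By [BGT], the kernel of $e^{it\Delta}$, smoothly truncated to frequency $\nu$, is $O(\min(\nu^2,|t|^{-1}))$ for $|t|\le c/\nu$. Both bounds follow by $TT^*$. The first uses the Hardy–Littlewood–Sobolev inequality, and the second uses Young's inequality.

For (b) we may conjugate one factor, so in both (b) and (c) the signs agree. Put $\zeta=\xi+\eta$ and
$$\gamma(\xi)=\xi\cdot(\zeta-\xi)=\tfrac14|\zeta|^2-|\xi-\tfrac12\zeta|^2,$$
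so that $|\xi|^2+|\eta|^2=|\zeta|^2-2\gamma(\xi)$. Restrict the product to any set $\Gamma$ of pairs $(\xi,\eta)$. By Plancherel and Cauchy–Schwarz, its squared norm with the weight $\rho(\lambda t)$ is
$$\lesssim\lambda^{-1}\sup_{\zeta,\tau}\#\{\xi\in\mathbb Z^2:\ (\xi,\zeta-\xi)\in\Gamma,\ |\gamma(\xi)-\tau|\le\lambda\}.\tag{4.2}$$
If $|\xi-\eta|\gtrsim\lambda$ on $\Gamma$, the points counted lie within $O(1)$ of a circle and inside a disc of radius $2\nu$. There are $O(\nu)$ of them. This proves (b) for $\nu\le\lambda/32$. The remaining case follows from (a) and the decay of $\rho$.

In (c) we also have $|\xi-\eta|^2\ge|\eta|^2-2K\lambda\gtrsim\lambda^2$. So the count $O(\nu)$ suffices when $K\lambda\ge c\nu^2$.

Suppose that $K\lambda<c\nu^2$. Split $u$ into angular sectors of aperture $K/\nu$. Each sector interacts only with directions of $\eta$ within $O(K/\nu)$ of its perpendicular. These sets of directions have bounded overlap, so by Cauchy–Schwarz it suffices to treat one sector.

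Consider the union of the unit squares centred at the points in (4.2). It lies in a sector of aperture $O(K/\nu)$, and on it
$$r=|\xi|\sim\nu,\qquad|\gamma-\tau|\lesssim\lambda,\qquad|\gamma|\lesssim K\lambda .$$
Since $r\partial_r\gamma=\gamma-r^2$, we have $|\partial_r\gamma|\gtrsim\nu$ there. On each ray $\gamma$ is quadratic in $r$, so the union meets the ray in a set of length $O(\lambda/\nu)$. Its area is therefore $O(K\lambda/\nu)$, and (4.2) gives (c). ∎

Let $|I|\lesssim1/\mu$. By Duhamel's formula, $U_\mu$ is on $I$ a superposition of free waves restricted to subintervals, with total weight at most
$$\min_I\|U_\mu\|_2+\int_I\|\mathcal F_\mu\|_2\,dt.\tag{4.3}$$
By Minkowski's inequality, (a) and (b) hold on $I$ for $U_\mu$ in place of $u$, with this factor. They also hold for $\mu^{2-k}\nabla^kh_\mu$, which is the convolution of $\operatorname{Im}U_\mu$ with a kernel of bounded mass.

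**Proposition 4.2.** *For every $q<\infty$ and every compact interval $J$ with $|J|\le1$, we have $\int_JL^q\,dt\lesssim_q1$.*

*Proof.* Let $l_\lambda=\|\nabla h_\lambda\|_\infty$. Bernstein's inequality gives $l_\lambda\lesssim1$ and $l_\lambda\lesssim\lambda^{-1/2}\|U_\lambda\|_4$. If $|I|\sim1/\lambda$, then (4.1), (4.3) and Lemma 4.1(a) give $\|U_\lambda\|_{L^4(I\times\mathbb T^2)}\lesssim\lambda\int_IL^C$. Use Jensen's inequality and sum over a partition of $J$. For a fixed exponent $C_0$ we get
$$\int_Jl_\lambda^4\lesssim\lambda^{-1}\int_JL^{C_0}\qquad\text{if }|J|\ge1/\lambda.\tag{4.4}$$
If $|J|<1/\lambda$, the left side is $O(1/\lambda)$. Thus, for $q\ge4$,
$$\|l_\lambda\|_{L^q(J)}\lesssim\lambda^{-1/q}\Big(1+\int_JL^{C_0}\Big)^{1/q}.\tag{4.5}$$
Summing in $\lambda$ gives $\int_JL^q\lesssim_q1+\int_JL^{C_0}$. For $q>C_0$, Young's inequality absorbs the last term. ∎

From now until the end of §6, $J$ is a compact interval with $|J|\le1$ on which $\mathcal Q\le\Lambda^4$. Define
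$$\mathcal M=\Lambda^{-1/4}+\int_JL^C\,dt,\qquad Z(t)=1+\|\nabla^2h\|_\infty+\|v\|_\infty+\Lambda^{-1}\|\nabla v\|_\infty .$$
Write $L_I=\sup_{I\cap J}L$ and $I_{\lambda,n}=[\frac{n-2}\lambda,\frac{n+2}\lambda]$. Let $\Xi_q(\lambda)$ be the sum of $L_I^q$ over those $I=I_{\lambda,n}$, $n\in\mathbb Z$, that meet $J$.

**Lemma 4.3.** *For every $q$, with constants and the exponent in $\mathcal M$ depending on $q$,*
$$\Xi_q(\lambda)\lesssim(\lambda+\lambda^{1/4}\Lambda^{3/4})\,\mathcal M,\qquad\int_JL^qZ^2\,dt\lesssim\mathcal M\,\Lambda\log\Lambda .\tag{4.6}$$

*Proof.* We may assume $q\ge5$. We first show that $\Xi_q(\Lambda)\lesssim\Lambda\mathcal M$. If $|J|\le\Lambda^{-1/2}$, this follows from $L\lesssim\log\Lambda$. Otherwise partition $J$ into intervals $I$ of length $\sim1/\Lambda$; it suffices to bound $\sum_IL_I^q$.

Since $\|\partial_t\nabla h_\mu\|_\infty\lesssim\mu^2$ and $l_\mu\lesssim c_\mu$,
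$$L_I\lesssim\min_IL+\sum_{\Lambda^{1/2}\le\mu\le\Lambda}\sup_Il_\mu .$$
For these $\mu$,
$$\sup_Il_\mu^q\lesssim\sup_Il_\mu^5\le\frac1{|I|}\int_Il_\mu^5+\int_I|(l_\mu^5)'|\lesssim\mu^2\int_Il_\mu^4 .$$
By (4.4), $\sum_I\sup_Il_\mu^q\lesssim\mu\mathcal M$. Minkowski's inequality in $\ell^q$ and a geometric sum in $\mu$ now give $\sum_IL_I^q\lesssim\Lambda\mathcal M$.

For $\lambda\ge\Lambda$ we have $\Xi_q(\lambda)\lesssim(\lambda/\Lambda)\,\Xi_q(\Lambda)$. For $\lambda\le\Lambda$ the sum $\Xi_q(\lambda)$ has $O(\lambda|J|+1)=O((\lambda\Lambda)^{1/2}\mathcal M)$ terms, and $\Xi_{2q}(\lambda)\lesssim\Xi_{2q}(\Lambda)$. Cauchy–Schwarz completes the first bound.

For the second, $v=\operatorname{Re}U-\psi$, so (3.4) and (3.6) give
$$Z\lesssim L^C\Lambda^{1/2}+\sum_\lambda(1+\lambda/\Lambda)\|U_\lambda\|_\infty .$$
By (4.1), (4.3) and Lemma 4.1(a),
$$\int_JL^q\|U_\lambda\|_\infty^2\,dt\lesssim c_\lambda^2\,\log(2\lambda)\,\Xi_{q+C}(\lambda).$$
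It remains to apply the triangle inequality and note that
$$\sum_\lambda(1+\lambda/\Lambda)\,c_\lambda\big[(\lambda+\lambda^{1/4}\Lambda^{3/4})\log2\lambda\big]^{1/2}\lesssim(\Lambda\log\Lambda)^{1/2}.\qquad∎$$

## 5. The modified energy

Define
$$\mathcal E=\tfrac12\big(\|w\|_2^2+R(w,w)+\|\Delta v\|_2^2+g\|v\|_2^2\big)-\tfrac14R^{(2)}_v(v,v).$$
Differentiate $\partial_t(v+Rv)+\Delta^2h+gh+N=0$ in time and pair with $w$. By the chain rule and (2.3),
$$\langle w,\partial_t^2(Rv)\rangle=\tfrac12\tfrac d{dt}R(w,w)+\tfrac32R'[v](w,w)+R'[w](v,w)+R^{(2)}_v(v,w),$$
$$\langle w,N_t\rangle=-R'[w](v,w)-\tfrac12R''[w,v](v,v),$$
$$\tfrac d{dt}R^{(2)}_v(v,v)=R^{(3)}_v(v,v)+2R''[w,v](v,v)+2R^{(2)}_v(v,w).$$
Every shape derivative in the direction $w$ cancels, leaving
$$\frac{d\mathcal E}{dt}=-\tfrac32R'[v](w,w)-\tfrac32R^{(2)}_v(v,w)-\tfrac14R^{(3)}_v(v,v).\tag{5.1}$$

To describe the main part of the first term, for $\beta\in\mathbb R^2$ and $\xi\ne0$ put
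$$\omega=\sqrt{(1+|\beta|^2)|\xi|^2-(\beta\cdot\xi)^2}\ \ge|\xi|,\qquad\kappa=\frac{\omega+i\beta\cdot\xi}{1+|\beta|^2}.$$
With $\omega_j,\kappa_j$ evaluated at $\xi_j$, and $f=\Delta^2h$, set
$$\Theta(\beta,\xi_1,\xi_2)=\frac{(i\xi_1-\beta\kappa_1)\,\kappa_2}{\omega_1\omega_2(\kappa_1+\kappa_2)},$$
$$\mathcal T(t)=\sum_{\xi_1,\xi_2\ne0}\hat f(\xi_1)\hat f(\xi_2)\int_{\mathbb T^2}\nabla m\cdot\Theta(\nabla h,\xi_1,\xi_2)\,e^{ix\cdot(\xi_1+\xi_2)}\,dx .$$

**Proposition 5.1.** *On $J$,*
$$|\mathcal E-\tfrac12\mathcal Q|\lesssim L^C\Lambda^3,\qquad\Big|\frac{d\mathcal E}{dt}+3\mathcal T\Big|\lesssim L^C(\Lambda^4+\Lambda^3Z^2).$$

The proof needs an approximation of $\Phi$ obtained by freezing the slope, an elementary form of the paralinearization in [AM]. Write
$$\operatorname{Op}(\sigma)f=\sum_\xi\sigma(x,z,\xi)\hat f(\xi)e^{ix\cdot\xi}.$$
At $\beta=\nabla h(x)$, define $a=e^{z\kappa}/\omega$ and $\mathbf e=(i\xi,\kappa)a$.

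**Lemma 5.2.** *If $f$ is real and has frequency $\lambda$, then*
$$\|\operatorname{Op}(\mathbf e)f\|_{L^2(z<0)}\lesssim L^C\lambda^{-1/2}\|f\|_2,$$
$$\|\bar D\Phi f-\operatorname{Op}(\mathbf e)f\|_{L^2(\Omega_d)}+\|(1-\vartheta)\operatorname{Op}(\mathbf e)f\|_{L^2(z<0)}\lesssim L^CZ\lambda^{-3/2}\|f\|_2 .$$

*Proof.* Say that $\sigma=\mathcal O(M)$ if
$$|\partial_\xi^\alpha\sigma|\lesssim L^CM\lambda^{-|\alpha|}e^{c\lambda z/L^2}\qquad\text{for }|\xi|\sim\lambda,\ z<0,\ |\alpha|\le4 .$$
A Fourier series in $\xi/\lambda$ writes $\operatorname{Op}(\sigma)$ as an absolutely convergent sum of translations followed by multiplications. Hence $\|\operatorname{Op}(\sigma)f\|_{L^2(z<0)}\lesssim L^CM\lambda^{-1/2}\|f\|_2$.

We have $a=\mathcal O(1/\lambda)$ and $\mathbf e,A\mathbf e=\mathcal O(1)$. One $x$-derivative of these symbols costs a factor $Z$. Multiplication by $1-\vartheta=O(|z|)$ gains a factor $1/\lambda$. This proves all the claims except the comparison with $\Phi f$.

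Put $\varepsilon=L^CZ\lambda^{-3/2}\|f\|_2$ and $\chi^a=\vartheta\operatorname{Op}(a)f$. The same rules give $\|\bar D\chi^a-\operatorname{Op}(\mathbf e)f\|_{L^2}\lesssim\varepsilon$. A direct computation shows that $\sigma=A\mathbf e=(i\xi-\beta\kappa,\omega)a$ satisfies
$$i\xi\cdot(\sigma_1,\sigma_2)+\partial_z\sigma_3=0,\qquad\sigma_3|_{z=0}=1 .\tag{5.2}$$
Let $\sigma^\flat$ be the convolution of $\sigma$ in $x$ with a mollifier at scale $1/\lambda$ whose spectrum lies in the disc of radius $\lambda/4$. Then $\sigma^\flat$ also satisfies (5.2), and $\sigma-\sigma^\flat=\mathcal O(Z/\lambda)$. So $W=\vartheta\operatorname{Op}(\sigma^\flat)f$ satisfies
$$W_3|_{z=0}=f,\qquad\|W-A\bar D\chi^a\|_{L^2}\lesssim\varepsilon,\qquad\|\operatorname{div}W\|_{L^2}\lesssim\lambda\varepsilon .$$
Moreover, the horizontal spectrum of $\operatorname{div}W$ lies in $|\xi|\ge\lambda/4$. Therefore, for every test function $\varphi$,
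$$\Big|\int_\Omega D(\Phi f-\chi^a)\cdot D\varphi\Big|=\Big|\int_{\Omega_d}(W-A\bar D\chi^a)\cdot\bar D\varphi+\varphi\operatorname{div}W\Big|\lesssim\varepsilon\|\bar D\varphi\|_{L^2(\Omega_d)}.$$
Take $\varphi=\Phi f-\chi^a$. ∎

*Proof of Proposition 5.1.* In (2.2) take $X=\vartheta(\Lambda z)v$, which is supported in the closure of $\Omega_{d/\Lambda}$. Then $\|DX\|_{L^\infty}\lesssim L\Lambda Z$ and $\|DX\|_{L^2}\lesssim L\Lambda^{1/2}$. By (3.1), (3.5) and (3.7),
$$\big\||DX|D\phi\big\|_{L^2}\lesssim L^C\min(\Lambda^{1/2}Z,\Lambda^{3/2}),\qquad\big\||DX|D\Phi w\big\|_{L^2}\lesssim L^C\Lambda^{5/2}Z .$$
Consequently
$$|R^{(2)}_v(v,v)|\lesssim L^C\Lambda^3,\qquad|R^{(2)}_v(v,w)|+|R^{(3)}_v(v,v)|\lesssim L^C\Lambda^3Z^2 .$$
Together with (3.1) and (3.7), this proves the first claim. By (5.1), it remains to show that $R'[v](w,w)=2\mathcal T$ up to the allowed error.

Use (2.1) with $X=\vartheta(z)v$. By (3.1) and (3.7), replacing $w$ by $-f=-\Delta^2h$ costs $L^C\Lambda^{7/2}Z\le L^C(\Lambda^4+\Lambda^3Z^2)$. The term in which $D$ falls on $\vartheta$ is $O(L^C\|v\|_\infty\Lambda^3)=O(L^C\Lambda^4)$. With $\chi=\Phi f$, what remains is, in the coordinates $(x,z)$,
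$$2\int_{\Omega_d}\vartheta\,\nabla v\cdot(\nabla_x\chi-\chi_z\nabla h)\,\chi_z .$$
Now $\|f_\lambda\|_2\lesssim\lambda^2c_\lambda$, so
$$\sum_\lambda\lambda^{-1/2}\|f_\lambda\|_2\lesssim\Lambda^{3/2},\qquad\sum_\lambda\lambda^{-3/2}\|f_\lambda\|_2\lesssim\Lambda^{1/2}.$$
By Lemma 5.2 we may replace $\bar D\chi$ by $\operatorname{Op}(\mathbf e)f$, and then $\vartheta$ by $1$ on all of $z<0$. The error is $O(L^C\|\nabla v\|_\infty Z\Lambda^2)=O(L^C\Lambda^3Z^2)$. Replacing $v$ by $m$ then costs $L^C\|\nabla\psi\|_\infty\Lambda^3\lesssim L^C\Lambda^4$. Integrating $e^{z(\kappa_1+\kappa_2)}$ over $z<0$ gives exactly $2\mathcal T$. ∎

## 6. The trilinear estimate

Fix $\theta\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\theta(t-n)=1$.

**Lemma 6.1.** *Let $u_0,u_1,u_2$ have frequencies $\lambda_0,\lambda_1,\lambda_2$, with maximum $\lambda$ and minimum $\nu$. Let $I=I_{\lambda,n}\subset J$. Suppose that, for some signs $\epsilon_j$,*
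$$\|u_j\|_2+\lambda^{-1}\|(\partial_t-i\epsilon_j\Delta)u_j\|_2\le1\quad\text{on }I .$$
*If $|F(\beta)|+|\nabla F(\beta)|\le(1+|\beta|)^C$, then*
$$\Big|\iint\theta(\lambda t-n)\,F(\nabla h)\,u_0u_1u_2\,dx\,dt\Big|\lesssim L_I^C\,\frac{\log2\lambda}{(\lambda\nu)^{1/2}} .$$

*Proof.* Translate time so that $n=0$. In this proof, $\lesssim$ also allows factors $L_I^C$, and $\|\cdot\|$ is the space-time $L^2$ norm. Put
$$H=\theta(\lambda t)F(\nabla h)/\rho(\lambda t),$$
extended by zero. Fix a Schwartz function $k$ on $\mathbb R\times\mathbb R^2$ with integral $1$ and spectrum in the unit ball. Let $H_K$ be the convolution of $H$ with $K^3\lambda\,k(K\lambda t,Kx)$. Its spectrum lies in $|\tau|\le K\lambda$, $|\xi|\le K$.

**Step 1: the coefficient.** We claim that, for $1\le K\le\lambda$ and every free wave $u$ of frequency between $\lambda/4$ and $\lambda$,
$$\|Hu\|+\|H_Ku\|\lesssim\lambda^{-1/2},\qquad\|(H-H_K)u\|\lesssim(K\lambda)^{-1/2}.\tag{6.1}$$
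The first bound holds because $\|H\|_{L^2_tL^\infty_x}\lesssim\lambda^{-1/2}$.

For the second, (4.1), (4.3) and Lemma 4.1(b) give, on $I$ and for $\mu\le\lambda$,
$$\mu\|u\nabla h_\mu\|+\|u\nabla^2h_\mu\|+\mu^{-1}\|u\,\partial_t\nabla h_\mu\|\lesssim(\mu/\lambda)^{1/2}.\tag{6.2}$$
For the last term we used $h_t=\operatorname{Re}U-\psi$ and $\|\nabla\psi_\mu\|_\infty\lesssim\mu$. The bound on the first term also holds for $\mu>\lambda$. Indeed, Lemma 4.1(a) on $O(\mu/\lambda)$ subintervals gives $\mu\|\nabla h_\mu\|_{L^4(I\times\mathbb T^2)}\lesssim(\mu/\lambda)^{1/4}$.

Let $|s|\le1/(K\lambda)$ and $|x'|\le1/K$. The difference $H(t+s,x+x')-H(t,x)$ vanishes unless both $t$ and $t+s$ lie in $I$. In that case its modulus is
$$\lesssim K^{-1}+|\nabla h(t+s,x+x')-\nabla h(t,x)| .$$
For frequencies $\mu\le K$, write the last difference as an integral of derivatives. For $\mu>K$, bound its two terms separately. Translates of free waves are free waves, so (6.2) gives
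$$\|(H(\cdot+s,\cdot+x')-H)u\|\lesssim K^{-1}\lambda^{-1/2}+\sum_{\mu\le K}K^{-1}(\mu/\lambda)^{1/2}+\sum_{\mu>K}(\mu\lambda)^{-1/2}\lesssim(K\lambda)^{-1/2}.$$
A general shift is a sum of $O(1+K\lambda|s|+K|x'|)$ such shifts. Averaging against the kernel proves (6.1).

**Step 2: free waves.** Let $u_0,u_1,u_2$ be free waves with the given frequencies and signs, and let $\sigma\in\mathbb R$. We claim that
$$\Big|\iint e^{i\sigma t}H\rho(\lambda t)\,u_0u_1u_2\Big|\lesssim(\lambda\nu)^{-1/2}\Big(\log2\lambda+\min(\nu,|\sigma|/\lambda)^{1/2}\Big).\tag{6.3}$$
By Lemma 4.1(a), $\|\rho(\lambda t)u_iu_j\|\lesssim1$. Pairing $H$ with the wave of highest frequency therefore bounds the left side by $\lambda^{-1/2}$.

Let $K_0$ be the least dyadic number $\ge1+|\sigma|/\lambda$. Let $K_1=c_1\nu$, where $c_1$ is a small absolute power of $2$. If $K_0>K_1$, the bound $\lambda^{-1/2}$ already implies (6.3). Otherwise write, with a dyadic sum,
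$$H=H_{K_0}+\sum_{K_0<K\le K_1}(H_K-H_{K/2})+(H-H_{K_1}).$$
Pairing the last piece with the wave of highest frequency gives $O((\lambda\nu)^{-1/2})$, by (6.1).

For the piece with index $K\in[K_0,K_1]$, the only frequencies that contribute satisfy
$$|\xi_0+\xi_1+\xi_2|\le K,\qquad\Big|\sum_j\epsilon_j|\xi_j|^2\Big|\le3K\lambda .$$
This is impossible if the three signs agree, since $c_1$ is small. Otherwise relabel so that $\epsilon_1=\epsilon_2=-\epsilon_0$. Then
$$|\xi_0|^2=|\xi_1|^2+|\xi_2|^2+O(K\lambda),\qquad|\xi_0|^2=|\xi_1+\xi_2|^2+O(K\lambda).$$
It follows that $|\xi_1\cdot\xi_2|\le C_1K\lambda$ for an absolute constant $C_1$, and that both $\lambda_0$ and $\max(\lambda_1,\lambda_2)$ are at least $\lambda/4$. We may therefore replace $u_1u_2$ by $[u_1u_2]_{C_1K}$. Lemma 4.1(c) gives
$$\|\rho(\lambda t)[u_1u_2]_{C_1K}\|\lesssim(K/\nu)^{1/2}.$$
Pair the coefficient with $u_0$ and use (6.1). The first piece contributes $O(\lambda^{-1/2}(K_0/\nu)^{1/2})$. Each of the $O(\log2\lambda)$ middle pieces contributes
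$$O\big((K\lambda)^{-1/2}(K/\nu)^{1/2}\big)=O\big((\lambda\nu)^{-1/2}\big).$$
This proves (6.3).

**Step 3: general $u_j$.** Choose $\tilde\theta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Fourier inversion in time gives
$$\tilde\theta(\lambda t)u_j=\int e^{i\sigma t}e^{i\epsilon_jt\Delta}f_j(\sigma)\,d\sigma,\qquad\int(1+\sigma^2/\lambda^2)\|f_j(\sigma)\|_2^2\,d\sigma\lesssim\lambda^{-1}.$$
By Cauchy–Schwarz,
$$\int\|f_j(\sigma)\|_2\,d\sigma\lesssim1,\qquad\int\min(\nu,|\sigma|/\lambda)^{1/2}\|f_j(\sigma)\|_2\,d\sigma\lesssim(\log2\nu)^{1/2}.$$
Apply (6.3) with $\sigma=\sigma_0+\sigma_1+\sigma_2$. The weight $\min(\nu,|\sigma|/\lambda)^{1/2}$ is subadditive, so the lemma follows. ∎

**Proposition 6.2.** *If $J=[t_0,t_1]$, $|J|\le1$, $\Lambda\ge2$ and $\mathcal Q\le\Lambda^4$ on $J$, then*
$$|\mathcal Q(t_1)-\mathcal Q(t_0)|\lesssim\Lambda^4\log\Lambda\,\Big(\Lambda^{-1/4}+\int_JL^C\,dt\Big).$$

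*Proof.* By Proposition 5.1, (4.6) and $L\lesssim\log\Lambda$, it suffices to prove
$$\Big|\int_J\mathcal T\,dt\Big|\lesssim\mathcal M\,\Lambda^4\log\Lambda .$$
Decompose the three factors $m,f,f$ of $\mathcal T$ into frequencies $\lambda_0,\lambda_1,\lambda_2$, and call the resulting piece $\mathcal T_{\lambda_0\lambda_1\lambda_2}$. Let $\lambda$ and $\nu$ be the largest and smallest of the three frequencies.

We have $\operatorname{Re}(\kappa_1+\kappa_2)\ge(|\xi_1|+|\xi_2|)/(1+|\beta|^2)$. So on the relevant annuli a Fourier series gives
$$\Theta=\frac1{\lambda_1+\lambda_2}\sum_{k=(k_1,k_2)\in\mathbb Z^4}F_k(\beta)\,e^{i(k_1\cdot\xi_1/\lambda_1+k_2\cdot\xi_2/\lambda_2)},\qquad|F_k|+|\nabla F_k|\lesssim\frac{(1+|\beta|)^C}{(1+|k|)^5}.$$
Recall that $m=\operatorname{Re}U$ and $f=\Delta\operatorname{Im}U$. Thus $\mathcal T_{\lambda_0\lambda_1\lambda_2}$ is a sum, with absolutely summable coefficients, of terms
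$$\mathcal A\int F(\nabla h)\,u_0u_1u_2\,dx,\qquad\mathcal A=\frac{\lambda_0\lambda_1^2\lambda_2^2}{\lambda_1+\lambda_2}\,c_{\lambda_0}c_{\lambda_1}c_{\lambda_2}.$$
Here $F$ is as in Lemma 6.1, and $c_{\lambda_j}u_j$ is a bounded Fourier multiplier applied to $U_{\lambda_j}$ or $\overline{U_{\lambda_j}}$. By (4.1), the $u_j$ satisfy the hypothesis of Lemma 6.1 up to a factor $O(L_I^C)$.

Insert the partition of unity $\theta(\lambda t-n)$. By Lemma 6.1 and (4.6), the intervals $I_{\lambda,n}\subset J$ contribute
$$\lesssim\mathcal A\,\frac{\log2\lambda}{(\lambda\nu)^{1/2}}\,(\lambda+\Lambda)\,\mathcal M .\tag{6.4}$$
Only $O(1)$ other intervals meet $J$. Hölder's inequality in $L^2\times L^4\times L^4$ bounds their contribution by $\mathcal A\lambda^{-1/2}(\log\Lambda)^C$. This is also bounded by (6.4), because $(\lambda+\Lambda)\nu^{-1/2}\mathcal M\ge\Lambda^{1/4}$.

It remains to sum (6.4). By symmetry assume $\lambda_1\le\lambda_2$. Put $r_j=\lambda_j/\Lambda$ and $\delta(r)=\min(r,1/r)$. Then
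$$\mathcal A\le\Lambda^4\,\delta(r_0)\,\delta(r_2)\min(r_1,1)^2,$$
$$\frac{(\lambda+\Lambda)\log2\lambda}{(\lambda\nu)^{1/2}}\lesssim\frac{(1+r_{\max})^{5/4}}{(r_{\max}r_{\min})^{1/2}}\log\Lambda\lesssim\frac{\log\Lambda}{\delta(r_0)^{3/4}\,\delta(r_2)^{3/4}\min(r_1,1)^{1/2}} .$$
The dyadic sum of $\delta(r_0)^{1/4}\delta(r_2)^{1/4}\min(r_1,1)$ over all $r_0$ and $r_1\le r_2$ is bounded independently of $\Lambda$. ∎

## 7. Local theory

We need local existence for arbitrary initial shapes, and persistence of regularity. Write $Y_s=\|(h,m)\|_{\mathcal H^s}$.

**Proposition 7.1.** *Smooth data with $h+b\ge2d$ give a smooth solution of (1.3), for a time depending only on $d$ and a bound for $Y_2(0)$. Suppose that on $[0,T]$ we have $h+b\ge d$ and $\|h\|_{H^4}+\|v\|_{H^2}\le K$. Then $Y_s(t)\le CY_s(0)$ for every integer $s\ge2$. The $\mathcal H^0$ distance between two such solutions is at most $C$ times their initial distance. Here $C=C(s,K,d,T,b,g)$.*

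*Proof.* **Step 1.** For $\frac12\le\sigma\le\frac52$, the map $h\mapsto S(h)\in\mathcal L(H^{\sigma-1},H^\sigma)$ is smooth on $\{h\in H^3:\min h>-b\}$. Its derivatives are bounded in terms of $\|h\|_{H^3}$ and $d$.

To see this, flatten the domain by $y=z+(1+z/b)h$, with $z/b=0$ if $b=\infty$. Then $Sm=\varphi|_{z=0}$, where $\varphi$ solves
$$\int\tilde A\bar D\varphi\cdot\bar D\varphi'+\langle\varphi|_{z=0},\varphi'|_{z=0}\rangle=\int\mathbf F\cdot\bar D\varphi'+\langle m,\varphi'|_{z=0}\rangle\quad\text{for all }\varphi',\tag{7.1}$$
with $\mathbf F=0$. Here $\tilde A$ is a smooth positive definite function of $(z,h,\nabla h)$. For $k=0,2$,
$$\|\bar D\varphi\|_{H^k}+\|\varphi|_{z=0}\|_2\le C(\|\mathbf F\|_{H^k}+\|m\|_{H^{k-1/2}}).$$
For $k=0$ this is the Lax–Milgram lemma. For $k=2$, differentiate twice in $x$ and recover the vertical derivatives from the equation. At fixed $z$, estimate the terms $\bar D\tilde A\,\bar D^2\varphi$ and $\bar D^2\tilde A\,\bar D\varphi$ in $L^4\times L^4$ and $L^2\times L^\infty$. By interpolation they are at most $\varepsilon\|\bar D\varphi\|_{H^2}+C_\varepsilon\|\bar D\varphi\|_{L^2}$, and so can be absorbed.

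Multiplication by $\tilde A$ on $H^k$ depends smoothly on $h\in H^3$. The resolvent identity therefore gives the claim for $\sigma=\frac12,\frac52$, and interpolation gives the rest.

**Step 2.** The relations $m=v+Rv$ and $m=v+Sm$ show that $Y_2$ is bounded in terms of $K$ and $d$. Below, constants may depend on $d$ and a bound for $Y_2$.

By translation invariance, $\partial_j\psi=S\partial_jm+S'[\partial_jh]m$, so $\psi$ is bounded in $H^3$. Hence
$$B=\frac{v+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h$$
are bounded in $H^2$. Formula (2.4), Step 1 and duality give
$$\|S'[\zeta]m\|_{H^2}\le C\|\zeta\|_{H^2},\qquad\|S'[\zeta]\|_{L^2\to L^2}\le C\|\zeta\|_\infty .\tag{7.2}$$
For $|\alpha|=s\ge2$, the commutator $[\partial^\alpha,S]m$ is $S'[\partial^\alpha h]m$ plus a sum of terms
$$S^{(j)}[\partial^{\alpha_1}h,\dots,\partial^{\alpha_j}h]\,\partial^{\alpha_0}m,\qquad\sum_i|\alpha_i|=s,\quad|\alpha_i|\le s-1 .$$
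By Step 1 each such term is bounded in $H^2$ by $C\prod_iY_{|\alpha_i|+1}$. Since $\sum_i(|\alpha_i|-1)_+\le s-2$, interpolation between $Y_2$ and $Y_s$ bounds this by $CY_s$. With (7.2) and the Moser product estimates,
$$\|[\partial^\alpha,S]m\|_{H^2}+\|\psi\|_{H^{s+1}}+\|N\|_{H^s}\le CY_s .$$

**Step 3.** On mean-zero functions, $1-S=(1+R)^{-1}$ is symmetric, bounded and coercive. Hence
$$e_s=\frac12\sum_{|\alpha|=s}\Big(\|\Delta\partial^\alpha h\|_2^2+\langle(1-S)\partial^\alpha m,\partial^\alpha m\rangle\Big)\sim Y_s^2 .$$
In $e_s'$ the top-order terms cancel, leaving
$$e_s'=-\sum_{|\alpha|=s}\Big(\langle\Delta\partial^\alpha h,\Delta[\partial^\alpha,S]m\rangle+\langle(1-S)\partial^\alpha m,\partial^\alpha(gh+N)\rangle+\tfrac12\langle S'[h_t]\partial^\alpha m,\partial^\alpha m\rangle\Big)\le Ce_s .$$
The same estimate holds for the Fourier–Galerkin truncations of (1.3). They therefore exist on a common time interval with uniform bounds in every $\mathcal H^s$, and compactness gives a smooth solution.

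For the difference of two solutions $(h,m)$ and $(\tilde h,\tilde m)$, use the same energy with $\alpha=0$. The commutator is replaced by $(S(h)-S(\tilde h))\tilde m$. Integrating (7.2) along the segment from $\tilde h$ to $h$ bounds this in $H^2$ by $C\|h-\tilde h\|_{H^2}$. It follows that $\|\psi-\tilde\psi\|_{H^1}$ and $\|N-\tilde N\|_2$ are bounded by a multiple of the $\mathcal H^0$ distance. Gronwall's inequality finishes the proof. This last argument needs only that both solutions lie in $C([0,T];\mathcal H^2)$. ∎

## 8. Proofs of the theorems

*Proof of Theorem 1.* Proposition 7.1 gives the unique maximal solution. Work on an interval $[0,T]\subset[0,T^*)$ where $h+b\ge2d$. Fix a large $n_0$ with $16^{n_0}>\mathcal Q(0)$. For $n\ge n_0$, let $t_n$ be the first time at which $\mathcal Q=16^n$, if there is one.

Let $n>n_0$ and $J=[t_{n-1},t_n]$. If $|J|\le1$, Proposition 6.2 with $\Lambda=2^n$ gives
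$$\tfrac{15}{16}\le Cn\Big(2^{-n/4}+\int_JL^C\,dt\Big).$$
If $n_0$ is large enough, then $\int_JL^C\ge c/n$. This inequality is trivial when $|J|>1$. Summing and using Proposition 4.2,
$$c\sum_{n_0<j\le n}\frac1j\le\int_0^{t_n}L^C\,dt\lesssim1+t_n .$$
Thus $n\le Cn_0e^{Ct_n}$, which proves (1.2).

If $T^*<\infty$ and the depth stays bounded below, then (1.2) and Proposition 7.1 continue the solution past $T^*$, a contradiction. This proves part 1. In part 2 it shows that $\liminf_{t\to T^*}\min_x h=-b$. The limit exists because $h\in L^\infty_tH^2$ and $h_t\in L^\infty_tL^2$ make $h$ uniformly continuous. Finally, $\|h\|_\infty\le C\|\Delta h\|_2\le C\sqrt{2E}$ excludes contact when $E<c_0b^2$. ∎

*Proof of Theorem 2.* (1) We use the Bona–Smith argument [BS]. Let $\mathsf W_n$ be the global smooth solution whose datum is the truncation of $\mathsf W(0)=(h_0,m_0)$ to $|\xi|\le2^n$. By (1.2) and Proposition 7.1, on any interval $[0,T]$,
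$$2^{ns}\|\mathsf W_{n+1}-\mathsf W_n\|_{\mathcal H^0}+2^{-n}\|\mathsf W_{n+1}-\mathsf W_n\|_{\mathcal H^{s+1}}\le C\sum_j2^{-|n-j|}\|\mathsf W(0)_{2^j}\|_{\mathcal H^s}.$$
The right side is square summable in $n$. By almost orthogonality, $\mathsf W_n$ converges in $C([0,T];\mathcal H^s)$, uniformly for data in a compact set. Each $\mathsf W_n$ depends continuously on the datum, by interpolation, and hence so does the limit. The limit solves (1.3), and uniqueness was proved in §7.

(2) Take the same approximations $(h_n,m_n)$. Their energies are bounded, because
$$\|v\|_2^2+R(v,v)=\langle(1-S)m,m\rangle\le\|m\|_2^2 .$$
Integrating along vertical segments down to a flat slab gives $\|\psi\|_2\le C(1+\|h\|_\infty)^{1/2}\|D\phi\|_{L^2}$. So the approximations are bounded in $L^\infty_t\mathcal H^0$. By (3.4) and Proposition 4.2, $\partial_tm_n$ is bounded in $L^2_{\rm loc}H^{-2}$.

Along a subsequence, $h_n\to h$ in $H^1$ and $m_n\to m$ in $H^{-1/2}$, locally uniformly in time. The uniform tail bound (4.5) upgrades this to $h_n\to h$ in $L^q_{\rm loc}W^{1,\infty}$ for every $q<\infty$. Along a further subsequence, $h_n(t)\to h(t)$ in $W^{1,\infty}$ for almost every $t$. At such times the variational problem (7.1) shows that $\psi_n\to S(h)m$ in $H^{1/2}$ and $\bar D\phi_n\to\bar D\phi$ in $L^2(z<0)$.

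By (2.1) and (2.3), with the cutoff in $X$ sent to infinite depth,
$$\langle N_n,\zeta\rangle=-\int_{\Omega_n}\partial_y\phi_n\,\nabla\phi_n\cdot\nabla\zeta .$$
This is bounded by the energy and converges for almost every $t$. Dominated convergence gives (1.3) in the sense of distributions. ∎
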